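\documentclass[12pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,esint}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{Problem}[thm]{Problem}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\NN}{\mathcal N}
\newcommand{\TT}{\mathcal T}
\newcommand{\uu}{\mathbf u}
\newcommand{\eps}{\varepsilon}
\newcommand{\id}{\operatorname{id}}
\newcommand{\med}{\operatorname{med}}
\newcommand{\rank}{\operatorname{rank}}
\newcommand{\inte}{\operatorname{int}}
\newcommand{\osc}{\operatorname{osc}}
\newcommand{\step}[1]{\medskip\noindent\underline{#1}\par\nobreak\smallskip}

\title[Non-interpenetration of three-dimensional bodies]{Non-interpenetration of three-dimensional bodies: weak and strong limits of homeomorphisms coincide}
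\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
A weak limit of injective deformations may squeeze parts of an elastic body onto surfaces, curves or points. We prove that, for every $2<p<\infty$, each weak $W^{1,p}$ limit of homeomorphisms from a bounded Lipschitz domain of $\R^3$ into $\R^3$ is a strong limit of piecewise affine homeomorphisms and of diffeomorphisms. Nothing is assumed about the Jacobian of the limit, and for $p<3$ the limit may be discontinuous. The statement is known to fail for $p=2$. For $p\ge3$ the common closure consists exactly of the Sobolev maps that are locally uniform limits of homeomorphisms. As a consequence, we identify the relaxation of quasiconvex energies under the injectivity constraint.
\end{abstract}

\maketitle

\section{Introduction}

The equilibria of a hyperelastic body with reference configuration $\Omega\subset\R^3$ are sought among the minimizers of
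$$
y\mapsto\int_\Omega W(\nabla y)\,dx-L(y),
$$
where $W$ is the stored energy density and $L$ is the work of the loads. Two particles cannot occupy the same place, so a natural set of competitors is
$$
\mathcal A=\{y\in W^{1,p}(\Omega;\R^3):\ y\text{ is a homeomorphism},\ \det\nabla y>0\text{ a.e.}\}.
$$
In this paper a homeomorphism, or embedding, of a three-dimensional set is always a sense-preserving homeomorphism onto its image.

The set $\mathcal A$ is not weakly closed, and the direct method leads to its weak closure. This causes two difficulties. We need to recognize the maps in the closure. We also need to know whether their energy can be reached by injective deformations, since otherwise the enlarged problem could have a lower minimum than the physical one.

Bene\v sov\'a, Campbell, Hencl and Kru\v z\'ik \cite{BCHK} met the same difficulties when deriving a theory of planar rods. They resolved them by showing that the uniform, weak and strong closures of injective curves agree in $W^{1,p}((0,1);\R^2)$. They pointed out that the corresponding question for maps from $\R^3$ to $\R^3$ is wide open.

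Here we answer that question for all $p>2$. The main difficulty is the set where the gradient of the limit has rank one or two. It can carry all of the energy, and the approximating homeomorphisms can fold and entangle it on ever finer scales that the limit does not record.

Section~\ref{sec:back} reviews earlier work. Section~\ref{sec:main} contains the results, and the remaining two sections contain their proofs.

\section{Background on limits of homeomorphisms}\label{sec:back}

The Ball--Evans problem asks whether a Sobolev \emph{homeomorphism} is a strong limit of diffeomorphisms. In the plane it was solved by Iwaniec, Kovalev and Onninen \cite{IKO} and by Hencl and Pratelli \cite{HP}. The closure problem asks the same about \emph{weak limits} of homeomorphisms. In the plane it was solved by Iwaniec and Onninen \cite{IO} for $p\ge2$ and by De Philippis and Pratelli \cite{DPP} for all $p\ge1$.

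In dimension three the two problems can have different answers. A recent pair of preprints by OpenAI \cite{OA} solves the Ball--Evans problem for $1\le p<\infty$. On the other hand, Dole\v zalov\'a, Hencl and Mal\'y \cite{DHM} found a weak $W^{1,2}$ limit of homeomorphisms that is not a strong limit of homeomorphisms. Hencl's survey \cite[Open problems 7 and 8]{He} asks what happens for the other exponents, in the version with a prescribed target domain. The theorem of \cite{OA} does not decide this. It replaces a weakly convergent sequence of homeomorphisms by a sequence of diffeomorphisms, which still converges only weakly.

We take three ideas from the strategy of \cite{OA}. The map is made affine at points of full rank with the help of immersions. The rest of the image is squeezed onto a two-dimensional polyhedron by means of a convex potential. Two coordinates on this polyhedron are represented by families of normal surfaces, which are reconnected along unwanted intersections. We prove the versions that we need and use no theorem from \cite{OA}. We also use the hyperbolic torus trick of Sullivan \cite{Su}, the finiteness argument of Kneser \cite{Kn}, and homogeneous extension as in Bethuel \cite{Be}.

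For a homeomorphism, the preimages of planes are embedded surfaces. For a limit of homeomorphisms they are not, and the preimages under the approximating maps may cross a given segment far too often. Lemma~\ref{cross} removes the excess crossings and is the main new topological ingredient. We then space the surfaces by taking barycenters in trees, which gives sharp gradient bounds directly.

\section{Main Results and Discussion}\label{sec:main}

From now on $\Omega\subset\R^3$ is a bounded Lipschitz domain and $2<p<\infty$. In \cite{BCHK}, non-interpenetration is defined by uniform approximation. For $p<3$ a limit of homeomorphisms can open cavities, so we allow a small exceptional set.

\begin{definition}\label{def}
A map $y\in W^{1,p}(\Omega;\R^3)$ is \emph{non-interpenetrative} if for every $\eps>0$ there are a homeomorphism $h:\Omega\to\R^3$ and countably many balls, whose radii have sum less than $\eps$, such that $|h-y|<\eps$ almost everywhere in $\{x\in\Omega:\operatorname{dist}(x,\partial\Omega)>\eps\}$ outside these balls. The set of such maps is denoted by $\NN$.
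\end{definition}

The homeomorphisms in the definition need not have any derivatives. Put $I(y)=\int_\Omega W(\nabla y)\,dx$ for $y\in\mathcal A$ and $I(y)=+\infty$ otherwise, and let
$$
I^{\rm rel}(y)=\inf\{\liminf_{k\to\infty}I(y_k):\ y_k\rightharpoonup y\text{ in }W^{1,p}(\Omega;\R^3)\}.
$$

\begin{thm}\label{relax}
Let $W:\R^{3\times3}\to\R$ be continuous and $0\le W(F)\le c(1+|F|^p)$. If $W$ is quasiconvex, then
$$
I^{\rm rel}(y)=\begin{cases}\int_\Omega W(\nabla y)\,dx&\text{if }y\in\NN,\\+\infty&\text{otherwise.}\end{cases}
$$
Even without quasiconvexity, if $L$ is continuous on $W^{1,p}(\Omega;\R^3)$, then $\int_\Omega W(\nabla y)\,dx-L(y)$ has the same infimum on $\NN$ as on the smooth embeddings of $\overline\Omega$.
\end{thm}

This follows from the next theorem, which is our principal result.

\begin{thm}\label{main}
Let $2<p<\infty$ and $y\in W^{1,p}(\Omega;\R^3)$. The following conditions are equivalent.
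\begin{enumerate}
\item The map $y$ is non-interpenetrative.
\item There are homeomorphisms $y_k\in W^{1,p}(\Omega;\R^3)$ with $y_k\rightharpoonup y$.
\item There are piecewise affine embeddings $y_k$ of $\overline\Omega$ with $y_k\to y$ in $W^{1,p}(\Omega;\R^3)$.
\end{enumerate}
In $(3)$ one may also take $C^\infty$ diffeomorphisms defined near $\overline\Omega$. If $p\ge3$, these conditions hold if and only if $y$ is a locally uniform limit of homeomorphisms.
\end{thm}

By \cite{DHM}, the implication from (2) to (3) is false for $p=2$. As in \cite{BCHK}, the image is free in Theorem~\ref{main}, so the body may touch itself. On a ball we can also keep the boundary fixed.

\begin{cor}\label{dirichlet}
Let $B$ be a ball and $2<p<\infty$. Every weak $W^{1,p}$ limit of homeomorphisms of $\overline B$ that equal the identity on $\partial B$ is a strong limit of Lipschitz homeomorphisms with the same boundary values.
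\end{cor}

\begin{remark}[An intrinsic condition]
A compact set is cellular if it is the intersection of closed topological balls, each contained in the interior of the previous one. A proper continuous surjection between domains of $\R^3$ with cellular fibres is a locally uniform limit of homeomorphisms, up to a reflection \cite{Ar}. Theorem~\ref{main} therefore applies to every such map in $W^{1,p}$. It is a Sobolev version of the cellular approximation theorem.
\end{remark}

The proof uses $p>2$ to obtain continuity on generic surfaces, and it gives no lower bound for the Jacobians of the approximations. It leaves the following questions untouched.

\begin{Problem}
Do the two closures coincide for $1<p<2$?
\end{Problem}

\begin{Problem}
Can the approximation preserve an arbitrary target domain? Can it be made to converge in an energy that blows up as $\det\nabla y\to0$?
\end{Problem}

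\section{Proof of Theorem \ref{relax}}

Below, $C$ denotes constants that depend only on $p$.

\begin{lemma}\label{closed}
The set $\NN$ is sequentially weakly closed.
\end{lemma}

\begin{proof}
Let $y_k\in\NN$, $y_k\rightharpoonup y$, $u=y_k-y$, and let $\eps,\lambda>0$. Consider the points $x$ at distance more than $\eps$ from $\partial\Omega$. Those for which $\int_{B_r(x)}|\nabla u|^p>\lambda r$ for some $r<\eps$ are covered by balls whose radii have sum at most $5\|\nabla u\|_p^p/\lambda$. At the other Lebesgue points, Poincar\'e's inequality on dyadic balls gives
$$
|u(x)|\le\fint_{B_r(x)}|u|+C\lambda^{1/p}r^{1-2/p}\qquad(r<\eps).
$$
Choose $\lambda$ large, then $r$ small, and then $k$ large. Since $y_k\to y$ in $L^p$, a homeomorphism that satisfies Definition~\ref{def} for $y_k$ and $\eps/2$ satisfies it for $y$ and $\eps$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{relax}]
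As $\mathcal A\subset\NN$, Lemma~\ref{closed} gives $I^{\rm rel}=+\infty$ outside $\NN$. For quasiconvex $W$ with the stated growth the integral is weakly lower semicontinuous \cite{AF}, which gives the lower bound. The integral is always continuous under strong convergence. Theorem~\ref{main} thus gives the upper bound and the last assertion.
\end{proof}

\section{Proof of Theorem \ref{main}}

Clearly (3) implies (2), and (2) implies (1) by Lemma~\ref{closed}. We first describe how (3) is obtained from (1).

A homeomorphism can be rebuilt from the preimages of three families of surfaces, and its gradient is governed by their spacing. A single family can be spaced well by putting it in normal position with respect to a fine mesh. Two families that have been spaced separately meet in superfluous closed curves, which can be removed by cutting and pasting. We have no such procedure for three families. We therefore make $y$ affine where it has full rank, and squeeze the rest of its image onto a two-dimensional polyhedron. Near this polyhedron at most two families meet.

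\subsection{Notation and tools}
We write PL for continuous and piecewise affine, and $\med$ for the median of three numbers. A \emph{collapse} is a PL map of $\R^3$ that is a limit of PL homeomorphisms of $\R^3$, locally uniformly and in $W^{1,p}_{\rm loc}$. An example is a PL map $\Phi$ for which $(1-t)\Phi+t\id$ is a homeomorphism when $0<t\le1$.

On a cube, each component of a PL map is a finite maximum of finite minima of affine functions. Hence composition on the left with a PL map preserves $W^{1,p}$ convergence of uniformly bounded maps. In particular, collapses can be composed. We also obtain the following fact for a compact polyhedron $Q$.
\begin{itemize}
\item[(S)] If $\Phi$ is a collapse, $v$ is a PL embedding of $Q$, and $R$ is a $W^{1,p}$ limit of PL homeomorphisms of $Q$ onto itself, then $\Phi\circ v\circ R$ is a $W^{1,p}$ limit of PL embeddings.
\end{itemize}

We use general position, collars and isotopy extension as in \cite{RS}, together with the following theorems.
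\begin{itemize}
\item[(T1)] A PL sphere in $\R^3$ bounds a PL ball \cite{Mo}, and a bicollared sphere bounds a topological ball \cite{Bw}.
\item[(T2)] An embedding of an open subset of $\R^3$ is a uniform limit of PL embeddings. It can be kept fixed on a compact set near which it is PL \cite{Mo,Ha}.
\item[(T3)] Suppose that embeddings converge uniformly, near a compact set, to an invertible affine map. After a uniformly small change in a given neighborhood of the set, they eventually equal the affine map on the set \cite{EK}.
\end{itemize}

If $\Gamma$ is a finite two-dimensional complex, then for almost every translation $\tau$ the trace of $y$ on $\Gamma+\tau$ is continuous and belongs to $W^{1,p}$ on each simplex. On the triangles it is differentiable almost everywhere and satisfies the area formula, since $p>2$.

\begin{lemma}\label{basic}
Let $y\in\NN$, and let $h_k$ be given by Definition~\ref{def} with $\eps=2^{-k}$.
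\begin{itemize}
\item[(a)] For almost every $\tau$ with $\Gamma+\tau\subset\Omega$, we have $h_k\to y$ uniformly on $\Gamma+\tau$.
\item[(b)] If $B_{8r}\subset\Omega$, then $\limsup_k\osc_{B_r}h_k\le Cr\big(\fint_{B_{8r}}|\nabla y|^p\big)^{1/p}$.
\item[(c)] On any open set where $y$ is continuous, $h_k\to y$ locally uniformly.
\item[(d)] If $p\ge3$, then $y$ is continuous and $|y(E)|\le\int_E|\det\nabla y|$ for compact $E\subset\Omega$.
\end{itemize}
\end{lemma}

\begin{proof}
The translations for which $\Gamma+\tau$ meets a given ball of radius $r\le1$ have measure at most $C_\Gamma r$. The Borel--Cantelli lemma and Fubini's theorem give (a). Similarly $h_k\to y$ almost everywhere.

A homeomorphism maps a cube into the convex hull of the image of its boundary. Applying (a) to boundaries of small cubes gives (c). For (b), choose a cube around $B_r$ whose boundary satisfies (a) and carries energy at most $Cr^{-1}\int_{B_{8r}}|\nabla y|^p$, and use Morrey's inequality.

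For $p\ge3$, (b) with exponent $3$ gives $(\osc_{B_r}y)^3\le C\int_{B_{8r}}|\nabla y|^3$. So $y$ is continuous and, by a Whitney covering, maps null sets to null sets. The area formula gives (d).
\end{proof}

This proves the last assertion of Theorem~\ref{main}.

\subsection{Reduction to a two-dimensional image}

\begin{lemma}\label{affine}
Let $y\in\NN$ and $\eps>0$. There are $\tilde y\in\NN$ with $\|\tilde y-y\|_{W^{1,p}}<\eps$ and finitely many disjoint balls on each of which $\tilde y$ is affine and invertible. Outside these balls, $\nabla\tilde y=\nabla y$ and $\det\nabla y=0$, except on a set of measure less than $\eps$.
\end{lemma}

\begin{proof}
Let $M$ be a closed orientable hyperbolic $3$-manifold. Write its universal cover as $\pi:H\to M$, where $H=\{|x|>1\}\cup\{\infty\}$. The complement of a closed ball in $M$ has a smooth immersion in $\R^3$ \cite{Wh2}. Enlarge the ball slightly, so that the fibres become finite, and identify its complement with the punctured manifold. Compose with a suitable diffeomorphism of $\R^3\cup\{\infty\}$ and delete the preimage of $\infty$. We obtain a finite set $S\subset M$, a number $\Lambda>1$ and an immersion $\beta:M\setminus S\to\R^3$ such that $\alpha=\beta\circ\pi$ is the identity on $\{|x|\ge\Lambda\}$.

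Fix a small $\sigma>0$ and remove from $H$ the open hyperbolic $\sigma$-balls about the points of $\pi^{-1}(S)$. The remaining set $H_\sigma$ has compact image under $\alpha$. Suppose first that $y$ is $\delta$-close to the identity in $W^{1,p}$ on a large ball around this image. If $\delta$ is small, Lemma~\ref{basic}(b) shows that $y$ and, for large $k$, the maps $h_k$ are uniformly close to the identity near $\alpha(H_\sigma)$. They therefore lift to maps $\hat y,\hat h_k:H_\sigma\to H$ that are hyperbolically close to the inclusion, with $\alpha\circ\hat y=y\circ\alpha$ and $\alpha\circ\hat h_k=h_k\circ\alpha$. The maps $\hat h_k$ are embeddings.

About each point of $\pi^{-1}(S)$ other than $\infty$, let a smooth radial map $c$ send the $3\sigma$-ball to its center. We take $c$ to be the identity outside the $4\sigma$-balls, with Lipschitz constant independent of $\sigma$. Set
$$
\tilde y=\id\ \text{ on }\{|x|\le1\},\qquad \tilde y=c\circ\hat y\ \text{ on }\{1<|x|<2\Lambda\},\qquad\tilde y=y\ \text{ elsewhere},
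$$
extending by constants to the $\sigma$-balls.

On each fundamental domain in $\{|x|<2\Lambda\}$, the Euclidean metric is a constant multiple of the hyperbolic one, up to a conformal factor with uniform smooth bounds. Hence the mean of $|\nabla(\hat y-\id)|^p$ over its part in $H_\sigma$ tends to zero with $\delta$, uniformly in the domain. The $4\sigma$-balls have total Euclidean volume $O(\sigma^3)$, and $\tilde y(x)-x\to0$ uniformly as $|x|\to1$. So $\tilde y\in W^{1,p}$. It is as close as we wish to the identity on $B_{2\Lambda}$ if first $\sigma$ and then $\delta$ is small.

To see that $\tilde y\in\NN$, extend $\hat h_k|_{H_{2\sigma}}$ over the $2\sigma$-balls by (T1), and replace $c$ by a nearby homeomorphism. The same formulas now define a homeomorphism of $\Omega$, which has the same image of $B_{2\Lambda}$ as $h_k$. It is uniformly close to $\tilde y$ near the unit sphere. On the remaining compact part of $H$, it is close to $\tilde y$ outside the preimage under $\alpha$ of the exceptional balls. There $\alpha$ is a local diffeomorphism with finitely many sheets. For large $k$ this preimage is thus covered by balls whose radii have small sum.

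After an affine normalization, the construction applies at all small scales at almost every point where $\det\nabla y\ne0$. By Vitali's theorem, apply it in finitely many disjoint balls whose union differs from this set by a set of small measure. The map becomes affine on the fraction $(2\Lambda)^{-3}$ of each ball. On the rest of the ball its Jacobian vanishes only on a small set. Repeating the procedure finitely many times, outside the affine balls already obtained, proves the lemma.
\end{proof}

For planar predecessors of the next lemma see \cite{ACP}.

\begin{lemma}\label{squeeze}
Let $E\subset\R^3$ be compact and $\eps>0$. There are a $1$-Lipschitz collapse $\Phi$ with $|\Phi-\id|\le2|E|^{1/3}+\eps$ and a finite decomposition of $\R^3$ into convex polyhedra $V_i$ with the following property. Each set $\Phi^{-1}(\inte V_i)$ is mapped onto $\inte V_i$ by a translation, and its closure misses $E$.
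\end{lemma}

\begin{proof}
Take a bounded open set $E'\supset E$ of nearly the same measure, and define $\rho$ by $|B_\rho|=9|E'|$. By Brenier's theorem \cite{Br}, there is a convex $\rho$-Lipschitz function $b$ on $\R^3$ whose gradient carries $9$ times Lebesgue measure on $E'$ to Lebesgue measure on $B_\rho$. The function
$$
\varphi(z)=\max_{a\in\R^3}\big(b(z+a)-\tfrac12|a|^2\big)
$$
is convex. Let $a(z)$ be a maximizer. At $z+a(z)$ the function $b$ is touched from above by a paraboloid with gradient $a(z)$ and unit Hessian. By convexity, $a(z)=\nabla b(z+a(z))\in\partial\varphi(z)$, and $\nabla b$ maps the ball of radius $s$ about $z+a(z)$ into a ball of radius $2s$. Since $2^3<9$, we get
$$
z+a(z)\notin E'\quad\text{and}\quad|a(z)|\le\rho\qquad\text{for all }z.
$$

Take a small $\kappa>0$ and then a very fine finite net $\{z_i\}$ in a fixed large ball. Let $\psi$ be the maximum of the affine functions that support $\varphi+\frac\kappa2|z|^2$ at $z_i$ with slopes $a_i=a(z_i)+\kappa z_i$. Let $V_i$ be the set where the $i$-th function is maximal. The map $\Phi=(\id+\partial\psi)^{-1}$ is PL and $1$-Lipschitz, and it moves points by at most $\max|a_i|$. It is a monotone operator, hence a collapse, and $\Phi^{-1}(\inte V_i)=\inte V_i+a_i$.

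Suppose that $z\in V_i$ and $z+a_i\in E$. Then $z$ lies in the large ball, so strong convexity forces $z$ to be close to $z_i$. Thus $z+a_i$ is close to $z_i+a(z_i)\notin E'$. This is impossible when $\kappa$ is small and the net is fine.
\end{proof}

\subsection{Removing excess crossings}
To \emph{change an embedding $h$ inside $U$} means to replace it by an embedding that agrees with $h$ outside $h^{-1}(U)$ and maps $h^{-1}(U)$ into $U$.

\begin{lemma}\label{extend}
Let $h$ be a PL embedding of a triangulated three-dimensional polyhedron $Q$ with $2$-skeleton $\Gamma$. Let $h'$ be obtained by a PL change of $h|_\Gamma$ inside a ball whose closure contains the image of no vertex. Then $h'$ extends to a PL embedding of $Q$.
\end{lemma}

\begin{proof}
For a tetrahedron $\sigma$, the spheres $h(\partial\sigma)$ and $h'(\partial\sigma)$ have equal winding numbers about each point outside the ball. So the vertices not in $\sigma$ are mapped outside $h'(\partial\sigma)$. Every point of $\Gamma\setminus\sigma$ is joined to such a vertex within $\Gamma\setminus\sigma$. Hence the inside of $h'(\partial\sigma)$ is a component of $\R^3\setminus h'(\Gamma)$. Extend over each $\sigma$ by (T1). The winding numbers near the vertices show that orientation is preserved.
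\end{proof}

\begin{lemma}\label{graphs}
Let $D$ be a disc and $G$ a finite graph. Suppose that $G\times[0,1]$ is PL embedded in $D\times[0,1]$, meets $D\times\{i\}$ exactly in $G\times\{i\}$ for $i=0,1$, and meets $\partial D\times[0,1]$ only in vertical segments that correspond to vertices of $G$. Then the two embeddings of $G$ in $D$ differ by an isotopy of $D$ that fixes $\partial D$.
\end{lemma}

\begin{proof}
Add $\partial D$ to $G$. The cyclic order of the strips around each vertex line is constant. A regular neighborhood of $G\times[0,1]$ is therefore a product, and it identifies neighborhoods of the two copies of $G$, preserving orientation. Its frontier consists of annuli that run from bottom to top. Each annulus separates the cylinder. So the dual tree of the annuli is isomorphic to the dual tree of their boundary circles in either end disc. The complementary planar regions thus correspond, and the identification extends to a homeomorphism of $D$ fixing $\partial D$. Alexander's trick gives the isotopy.
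\end{proof}

\begin{lemma}\label{cross}
Let $\Gamma$ be a finite complex that is a union of triangles. Let $g:\Gamma\to\R^3$ be continuous and $W^{1,p}$ on each simplex, and let PL embeddings $h_k$ converge uniformly to $g$. For almost every $t$, each point of the plane $\Pi=\{z_3=t\}$ is the center of arbitrarily small cubes $U$ with the following property. For large $k$, we can change $h_k$ inside $U$ to a PL embedding under which every edge $e$ meets $\Pi\cap U$ transversally in at most $\#\big(e\cap g^{-1}(\Pi\cap U)\big)$ points.
\end{lemma}

\begin{proof}
Cut the triangles along generic lines to obtain a sequence of arbitrarily fine subdivisions into polygons, called cells, on whose edges $g$ is absolutely continuous. By the area formula, almost every $t$ has two properties. On the edges of each subdivision, the equation $g_3=t$ has finitely many solutions, none is a vertex, and $g_3$ has a nonzero derivative at each. Moreover, almost every line in $\Pi$ parallel to a coordinate axis has finitely many preimages, at which $g$ is differentiable and transverse to the line.

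Take $U$ so small that only its center can lie both in $\Pi\cap\overline U$ and on the image of an original edge. Let $D\subset\Pi\cap U$ be a rectangle around the center with sides on such lines. We choose it so that its corners miss $g(\Gamma)$ and its sides miss the images of the edges of all the subdivisions. Fix a subdivision in which each cell contains at most one point of $g^{-1}(\partial D)$, and in which the images of cells are much smaller than $D$ and than its distance from $\partial U$. Add vertices so that $g_3=t$ has at most one solution on each edge. We write $h$ for $h_k$ with $k$ large, and for its modifications.

\emph{Flattening along $\partial D$.} Let $q\in\partial D\cap g(\Gamma)$. Say that $q=0$ and that the side of $D$ lies on the $z_1$-axis. Take $b$ large and then $r$ small. Only small discs around the points of $g^{-1}(q)$ are mapped near the box $[-br,br]\times[-r,r]^2$. On these discs $|g_1|<br/2$, and $(g_2,g_3)$ is within $o(r)$ of an invertible affine map. In general position, $h$ meets the lateral surface $A$ of the box in circles, which lie in an annulus in each disc. A circle is essential in its annulus exactly when it is essential in $A$, and each annulus contains an essential circle.

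In each disc, delete the inside of the outermost essential circle. If inessential circles remain, take one that is innermost on $A$. Replace the disc that it bounds in the annulus by the disc that it bounds in $A$, pushed off $A$. After finitely many repetitions the image misses the open box. Cap the essential circles by disjoint discs in the box that are flat and perpendicular to the axis over $[-r/2,r/2]^2$. No edge has been changed.

Let $m$ be an integer to be fixed below, and put $t_i=t+is$ with $s>0$ small. Consider the discs $D_i=D\times\{t_i\}$ for $1\le i\le m$, the annulus $L=\partial D\times[t,t_{m+1}]$, and $O=\Pi\setminus\inte D$. The set $h(\Gamma)\cap L$ consists of vertical segments, at most one in each cell. We call them slits and count them as edges. No other edge meets both $O$ and some $D_i$. By differentiability, for small $s$ and large $k$,
\begin{equation}\label{order}
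\text{the indices of the discs crossed along an edge form a monotone sequence.}
\end{equation}
Here an index may be repeated many times.

\emph{Normalization.} We now move the surfaces and keep $h$ fixed. Suppose that a cell that meets the discs contains a circle of intersection with $O\cup\bigcup D_i$. Take one that is innermost in the cell. It encloses no slit, because the arcs that start on a slit must end on the boundary of the cell. It also bounds a disc in $D_i$ or, being small, in $O$. Replace this disc by a parallel copy of the disc in the cell. In this way we remove all such circles.

Next suppose that an arc of some $D_i$ in a cell has both ends on one edge. By \eqref{order}, the half-disc that it cuts off contains no slit. Choose an outermost such arc. Its half-disc misses $O$, since neither a circle nor an arc of $O$ can lie in it. Push $D_i$ across the half-disc. This removes two points from the edge. Remove any new circles as before, and repeat.

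The process ends. It takes place in $U$, keeps the surfaces disjoint, and only deletes crossing points, so \eqref{order} persists. Now the discs meet each cell in arcs that join different edges.

\emph{A product region.} Consecutive discs bound, together with $L$, a ball that misses $O$. The arcs and slits divide the cells into regions. Call a region a rectangle if it is bounded by two arcs and two edge segments without vertices. The number of other regions has a bound $m_0$ that depends only on the subdivision, because the arcs in a cell fall into boundedly many parallel classes. With $m=2m_0+3$, two adjacent balls contain only rectangles. Call their union $Y$, and the three discs $D_-,D_0,D_+$.

The rectangles make $h^{-1}(Y)$ an interval bundle over a graph, and its fibres over the vertices are segments of edges. All fibres in one component cross the three discs in the same order. By \eqref{order}, a component either misses $D_0$, or its fibres run from $D_-$ to $D_+$. The components of the second kind form a product $G\times[0,1]$. Each edge contains at most one of its fibres. Each of its components meets $D_0$ in parallel copies of a component of $G$.

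\emph{Untangling.} In each of these components, delete the part between the first and the last copy. The first copies define an embedding of $G$ in $D_0$, and so do the last copies. Apply Lemma~\ref{graphs} to the initial parts, to the whole product, and to the final parts. It shows that the two embeddings are isotopic relative to $\partial D_0$. Push the two halves of $Y$ apart and insert the trace of the isotopy between them. This is a new embedding of $\Gamma$, and a middle disc $D'$ meets each edge at most once. It meets only edges on which $g$ crosses $D$.

The disc $D'$, a part of $L$, and the modified $O$ form a plane that agrees with $\Pi$ outside a compact subset of $U$. By (T1), a PL homeomorphism supported in $U$ takes it to $\Pi$. Compose with this homeomorphism.
\end{proof}

\subsection{The construction}

\begin{proof}[Proof of Theorem \ref{main}]
Let $y\in\NN$. Since $\Omega$ is Lipschitz, there are PL embeddings $\psi$ of a neighborhood of $\overline\Omega$ into $\Omega$ that tend to the identity in the Lipschitz norm. For them $y\circ\psi\to y$ in $W^{1,p}$. It is therefore enough to approximate $\nabla y$ in $L^p(Q)$ by gradients of PL embeddings, where $Q\subset\Omega$ is a finite union of closed dyadic cubes. Diffeomorphisms are then given by \cite[Theorem A]{CDV}, which states that a PL homeomorphism of a domain in $\R^3$ can be approximated by diffeomorphisms uniformly and in $W^{1,p}$. In the first two steps, ``small'' means as small as we wish.

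\step{Step 1 - Reduction in the reference configuration:}

Take $\tilde y$ from Lemma~\ref{affine}, and let $Z_0$ be the union of its affine balls. Let $\eta,\delta>0$. Cover most of $Q\setminus Z_0$ by finitely many disjoint cubes $Q_i$, with matrices $A_i$ of rank at most two, such that
$$
\sum_i\int_{Q_i}|\nabla\tilde y-A_i|^p<\delta
$$
and $\rank A_i=\rank\nabla y$ outside a set of small measure. Tile most of $Q_i$ by cubes of side $2r$, rotated so that some of their axes span $\ker A_i$. Rescale such a cube to $[-1,1]^3$. For each of these axes in turn, replace the coordinate $x_j$ by
$$
\med(-d,x_j,d),\qquad d=\eta^{-1}(|x|_\infty-1+\eta)^+.
$$
This defines a collapse $\theta$ that is the identity outside the small cubes. Inside them $A_i\nabla\theta=A_i$ and $|\nabla\theta|\le C\eta^{-3}$. On the \emph{core} $[-1+\eta,1-\eta]^3$ it is the projection along $\ker A_i$. Consequently, as $r\to0$,
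\begin{equation}\label{theta}
\fint_{|\tau|<r}\int_Q\big|\nabla\tilde y(\theta(x)+\tau)\nabla\theta(x)-\nabla\tilde y(x)\big|^p\,dx\,d\tau\le C\eta^{-3p}\delta+o(1).
\end{equation}
We take $\eta$, $\delta$ and $r$ small, in this order.

Now take a much finer dyadic grid, of mesh $s$. Let $Z$ be the union of its cubes in $Q\cap Z_0$ at distance more than $2r$ from $\partial Z_0$. If $p\ge3$, put $R=\theta$. If $p<3$, put $R=\theta\circ\rho$, where $\rho$ is the identity on the grid cubes contained in $Z$ or in a core, and projects every other cube $q$ from its center onto $\partial q$. For $p<3$ this projection is a $W^{1,p}$ limit of piecewise smooth radial homeomorphisms, hence of PL homeomorphisms \cite{Wh1}, and
$$
\int_q|\nabla(u\circ\rho)|^p\le Cs\int_{\partial q}|\nabla u|^p.
$$
Use this for $u=\tilde y(\theta(\cdot)+\tau)$, average over $\tau$, and sum over $q$. The averaged energy density is bounded and piecewise continuous. As $s\to0$, the sum is therefore at most $C$ times its integral outside $Z$ and the cores, which is small.

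In both cases $X=R(Q)$ is a polyhedron. Triangulate it compatibly with $\theta$. Let $\mathcal W$ be the space of continuous maps on $X$ that are $W^{1,p}$ on every simplex, with the sum of these norms and the uniform norm. Then $u\mapsto u\circ R$ is bounded from $\mathcal W$ to $W^{1,p}(Q)$. By \eqref{theta}, we can choose $\tau_0$ so that, for $f=\tilde y(\cdot+\tau_0)$, the norm $\|\nabla(f\circ R)-\nabla y\|_p$ is small. We also take $\tau_0$ to be a point of approximate continuity of $\tau\mapsto\tilde y(\cdot+\tau)|_X\in\mathcal W$.

The compact set $f(X\setminus\inte Z)$ has small volume. For $p\ge3$ this follows from Lemma~\ref{basic}(d). For $p<3$ the volume is zero, since $X\setminus\inte Z$ is at most two-dimensional. From here on the two cases are treated alike.

\step{Step 2 - Reduction in the deformed configuration:}

The map $f\circ R$ sends the cores of rank one to finitely many rectifiable curves. Cover their union, up to small length, by finitely many disjoint small cubes in which it lies very close to a central axis. In such a cube, with axis $z_1$, replace $z_j$ for $j=2,3$ by $z_j-\med(-b,z_j,b)$. Here $b$ is a small multiple of the distance from the boundary of the cube. The resulting collapse $\Phi_1$ is close to the identity, has Lipschitz constant close to $1$, and maps a neighborhood of most of the curves into the axes.

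Triangulate $Z$ so that $\Phi_1\circ f$ is affine on each simplex. Let $E$ consist of the axes and the images under $\Phi_1\circ f$ of $X\setminus\inte Z$ and of the $2$-skeleton of $Z$. Let $\Phi_2$ and $V_i$ be given by Lemma~\ref{squeeze}, and put
$$
g=\Phi_2\circ\Phi_1\circ f,\qquad K=\bigcup\partial V_i.
$$
We have $|\nabla(g\circ R)|\le(1+o(1))|\nabla(f\circ R)|$, and $g-f$ is uniformly small. By uniform convexity of $L^p$, the gradient of $g\circ R$ is close to $\nabla y$.

Thus, given $\eps>0$, we can arrange the following for a compact set $F\subset Q$ and a finite graph $K^1\subset K$.
\begin{itemize}
\item[(i)] Either $g(X)$ misses $\inte V_i$, or the preimage of $\inte V_i$ in $X$ is an open polytope, compactly contained in $\inte Z$, on which $g$ is affine and invertible.
\item[(ii)] $g\circ R(F)\subset K^1$.
\item[(iii)] $\|\nabla(g\circ R)-\nabla y\|_p^p<\eps$ and $\int_{\{\rank\nabla(g\circ R)\le1\}\setminus F}|\nabla(g\circ R)|^p<\eps$.
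\end{itemize}
There is only one polytope in (i) because $g|_Z$ is a uniform limit of homeomorphisms. The second bound in (iii) holds because $F$ contains most of $\{\rank\nabla y=1\}$ and rank is lower semicontinuous. Properties (i) and (ii) survive a uniformly small change of $f|_X$ away from the polytopes.

\step{Step 3 - Coordinates in the target:}

Enlarge $K^1$ so that, near $g(X)$, it cuts $K$ into convex polygons. For small $\ell$, take a triangulation $\TT$ of $\R^3$ of mesh at most $C\ell$, with $K$ and $K^1$ as subcomplexes. Near $g(X)$ we require that its edges on $K^1$ have length at least $\ell$. Its triangles on $K$ must have inradius at least $c_K\ell$, and at least $\ell/10$ outside the $C_K\ell$-neighborhood of $K^1$. Such a triangulation is obtained by meshing the polygons first and then extending into the $V_i$.

For a vertex $w$ of $\TT$, define $\lambda_w$ at the barycenter of a simplex to be $1$ if the simplex contains $w$ and $0$ otherwise. Extend it affinely over the barycentric subdivision. The map $\lambda=(\lambda_w)_w$ identifies $\R^3$ with the cube complex
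$$
\mathcal C=\{(s_w):\ 0\le s_w\le1,\ \max_ws_w=1,\ \{w:s_w>0\}\text{ spans a simplex}\}.
$$
Its inverse $\iota$ is PL, with $|\nabla\iota|\le C\ell$. On the $j$-skeleton of $\TT$, at most $j$ coordinates lie in $(0,1)$. Moreover, by (iii), for small $\ell$,
$$
\ell^p\int_{\{\rank\nabla(g\circ R)\le1\}\setminus F}|\nabla(\lambda\circ g\circ R)|^p\le C\eps.
$$
Indeed, the tangential derivative of $\ell\lambda$ along $K^1$ and $K$ is at most $C$, except in a shrinking neighborhood of $K^1$ with $K^1$ removed. There it is bounded independently of $\ell$.

Put $\xi_w=\med\big(0,\frac{\lambda_w-\gamma}{1-2\gamma},1\big)$, $u_w=\xi_w\circ g$ and $\uu=(u_w\circ R)_w$. As $\gamma\to0$, we have $\uu\to\lambda\circ g\circ R$ strongly. We fix $\gamma$ so that
\begin{equation}\label{small}
\|\nabla(\iota\circ\uu)-\nabla y\|_p^p<\eps,\qquad\ell^p\int_P|\nabla\uu|^p<C\eps,\qquad P=\{\rank\nabla\uu\le1\}\setminus F.
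\end{equation}

The level sets $\{\xi_w=t\}$, $0<t<1$, are spheres that fill a \emph{shell} around $w$. Intersections of three shells stay away from the $2$-skeleton of $\TT$. Intersections of two shells stay away from its $1$-skeleton. Choosing finitely many spheres in each shell gives the $2$-skeleton of the cell complex dual to a subdivision of $\mathcal C$. In particular, the double curves form a connected graph on each sphere, and the complementary regions of the spheres are balls. We call this the \emph{standard} arrangement.

\step{Step 4 - An embedding with few crossings:}

Triangulate $Q$ compatibly with $X$, $Z$ and the polytopes in (i), so that every $u_w$ is affine on each simplex in these polytopes. Order the vertices. This identifies each $m$-simplex with $\{1\ge x_1\ge\dots\ge x_m\ge0\}$. The hyperplanes $x_i\in\frac1n\mathbb Z$ and $x_i-x_j\in\frac1n\mathbb Z$ define a subdivision of $Q$, which we call the $n$-th mesh. Each small $m$-simplex has edges $e_1,\dots,e_m$ parallel to the axes. On it we set
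$$
D_nu=\Big(\sum_{i=1}^m\Big(\fint_{e_i}|\partial_iu|\Big)^2\Big)^{1/2}.
$$

To make the meshes generic, replace $f(x)$ by $f(x+\chi(x)\tau)$. Here $\chi$ is PL, vanishes near the polytopes, and equals $1$ outside $\inte Z$. By the choice of $\tau_0$, properties (i), (ii) and \eqref{small} persist for a set of $\tau$ of positive measure. By continuity of translations in $L^p$, for almost every such $\tau$ and along a subsequence of $n$,
\begin{equation}\label{discrete}
D_nu_w\to|\nabla u_w|\quad\text{in }L^p
\end{equation}
on each original simplex of $X$, in its own coordinates. On $Z$ this is immediate, as $u_w$ is PL there. By Lemma~\ref{basic}, we may also assume that $g$ is a uniform limit of homeomorphisms on the union of $X$ and the $2$-skeleton of any mesh, and is $W^{1,p}$ on each simplex of this union.

Fix $n$. Below, $o(1)$ refers to $n\to\infty$. Only the finitely many shells that meet a neighborhood of $g(X)$ will be altered. Divide $[0,1]$ into very short intervals $I_j$ whose endpoints include the values of all $u_w$ at the mesh vertices in $X$. Choose levels $t_{w,j}\in I_j$ independently at random. By the area formula, with probability close to one,
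\begin{equation}\label{count}
\sum_j|I_j|\,\#\{x\in e:u_w(x)=t_{w,j}\}\le\int_e|u_w'|+n^{-2}
\end{equation}
for all $w$ and all mesh edges $e\subset X$. Almost surely, the image of a crossing point lies on only one of the chosen spheres. Cover each shell by countably many PL charts whose third coordinate is $\xi_w$. Almost surely, Lemma~\ref{cross} applies to our levels in all these charts.

Take a homeomorphism very close to $g$. By (T3) and (T2), we may assume that it is PL and equals $g$ on the polytopes, except in a thin boundary layer. At the finitely many remaining crossing points, apply Lemma~\ref{cross} in disjoint small neighborhoods, followed by Lemma~\ref{extend}. We obtain a PL embedding $v$ of $Q$ such that:
\begin{itemize}
\item each chosen sphere meets $v(e)$ in no more points than are counted for it in \eqref{count};
\item $|v-g|=o(1)$ on $X$;
\item $v=g$ on the simplices of $X$ whose images are farther than a distance $o(1)$ from $K$.
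\end{itemize}
On tetrahedra, the second property follows from the convex hull property of homeomorphisms.

\step{Step 5 - Spacing one family of spheres:}

Fix $w$. We put the spheres $\{\xi_w=t_{w,j}\}$ in normal position with respect to the mesh of $v(X)$, by Kneser's procedure \cite{Kn}; see \cite[Section 3.3]{Ma}. It consists of compressions along discs in triangles or tetrahedra, and of isotopies that remove two points from an edge. After a compression, we keep the sphere that separates $w$ from infinity and discard the other one. In the end, each piece of a sphere in a simplex is a point, arc or disc that separates its vertices and meets each edge at most once.

No points are added on the edges. Each sphere stays near its original position and the simplices that it originally met, so it remains within $o(1)$ of that position. No move originates in a simplex where $v=g$. The spheres are therefore unchanged outside an $o(1)$-neighborhood $N$ of the $2$-skeleton of $\TT$. To see that no part outside $N$ is discarded, note that it can be crossed by a path from $w$ to infinity that meets the sphere only once.

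In a simplex $\sigma$ of the mesh, the pieces have a dual tree. Give length $|I_j|$ to each edge that corresponds to a piece of the $j$-th sphere. The vertices of $\sigma$ determine points $p_i$ in this tree. Send the point with barycentric coordinates $\mu_i$ to the unique minimizer of
$$
q\mapsto\sum_i\mu_i\,d(q,p_i)^2.
$$
If $q$ is interior to an edge of the tree, its preimage is the hyperplane section
\begin{equation}\label{bary}
\sum_i\mu_i\,\epsilon_i\,d(q,p_i)=0,
\end{equation}
where $\epsilon_i=\pm1$ indicates on which side of $q$ the point $p_i$ lies. These sections are disjoint normal pieces of the given types, and they match across faces. Mapping each edge of the tree to its interval $I_j$, we obtain a PL function $u_w^n:X\to[0,1]$. It equals $u_w$ on the simplices in the polytopes where nothing was changed.

By \eqref{bary}, over an edge of the tree, $u^n_w$ is the restriction of an affine function whose values at the $i$-th and $k$-th vertices differ by at most $d(p_i,p_k)$. This distance is bounded by the left-hand side of \eqref{count}. Hence
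$$
|\nabla u_w^n|\le D_nu_w+C/n.
$$
Also $u_w^n\to u_w$ uniformly, because each sphere stayed within $o(1)$ of its original position. By \eqref{discrete} and uniform convexity, $u_w^n\to u_w$ in $\mathcal W$. So
\begin{equation}\label{strong}
\uu^n=(u^n_w\circ R)_w\to\uu\quad\text{uniformly and in }W^{1,p}(Q).
\end{equation}

The normal pieces determine the spheres and their collars up to an isotopy that preserves the simplices. Move the spheres to the flat position \eqref{bary} and thicken them. We get disjoint \emph{walls} $S^2\times I_j'$ in $\R^3$, where $I_j'\subset\inte I_j$ is closed and has nearly full length. Their transverse coordinate $\xi_w'$ equals $u^n_w\circ v^{-1}$ on $v(X)$. Outside $N$ they are the standard sets $\{\xi_w\in I_j'\}$, with $\xi_w'=\xi_w$. Each wall lies within $o(1)$ of the corresponding standard one.

We do this separately for each $w$, keeping $v$ fixed. For large $n$, no three walls meet in $N$.

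\step{Step 6 - Joining the families:}

We first arrange that walls intersect in products. Consider the intersection of two walls near a triangle of $\TT$. There $(\xi'_w,\xi'_{w'})$ is a PL map to a rectangle. Make it simplicial, and let $\Sigma$ be the $1$-skeleton in the rectangle. The map is a product over each component of the complement of $\Sigma$, and is a product along each open edge of $\Sigma$.

Delete from the intervals $I_j'$ small neighborhoods of their endpoints and of the coordinates of all vertices of all the graphs $\Sigma$. For a very small $\zeta$, choose disjoint closed intervals $J$, of lengths between $\zeta$ and $2\zeta$, that nearly fill the rest. An edge of $\Sigma$ that meets a rectangle $J\times J'$ is neither horizontal nor vertical. Replace its middle part by a strictly monotone staircase that stays within $C\zeta$ of it and runs through the gaps between the rectangles. Both curves are $1$-Lipschitz graphs over a diagonal. The replacement is therefore effected by a $C$-Lipschitz PL homeomorphism $\Psi$ supported within $C\zeta$ of $\Sigma$. It is isotopic to the identity through maps that keep these edges strictly monotone.

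Replace the pair of coordinates by its composition with $\Psi$. Let $\Psi$ fade out along the isotopy just outside $N$, where the walls are standard, and enlarge $N$ slightly. The extra gradient caused by fading tends to zero with $\zeta$. Horizontal and vertical lines remain transverse to the moving edges, so each set $\{\xi'_w\in J\}$ is still a product $S^2\times J$. These sets are our walls from now on. Two of them meet in a product of $J\times J'$ with a compact $1$-manifold.

Near each point where a standard double curve crosses the $2$-skeleton of $\TT$, this $1$-manifold has exactly two standard ends. So it consists there of one arc and possibly some closed curves. We call these closed curves \emph{superfluous}. Each lies in a ball of radius $o(1)$ and meets no third wall. On each sphere, the other double curves form a graph with the same vertices, adjacencies and cyclic orders as the standard graph. Being connected, it cuts the sphere into discs that correspond to the standard discs.

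Each superfluous curve lies inside two of these discs. Cut the discs along all superfluous curves. At each curve, join the outer side in either disc to the inner side in the other. The pieces are planar regions, and a piece whose outer boundary is superfluous is now attached along that boundary to exactly one other piece. So the component that contains the boundary of an original disc is a finite tree of planar regions with every inner boundary filled. It is again a disc. Discard all other components.

For the walls, this exchange is performed in the tubes $S^1\times J\times J'$. Rescale and reflect their transverse coordinates to $(s,s')\in[0,1]^2$. The two connections are then the triangles $s+s'<1$ and $s+s'>1$, with transverse coordinate $s+s'$. Shortening all $J$ slightly makes the two connections disjoint. As the intervals have comparable lengths, the gradients of the new transverse coordinates are pointwise at most $C$ times the sum of the old ones.

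The new arrangement has the combinatorial type of the standard one. Map it to the standard one, preserving transverse coordinates. Use the identity on the triple intersections and the product structure on the tubes between them, and cone over the discs. By (T1), this map extends over the complementary balls to a PL homeomorphism $\Theta$ of $\R^3$.

Let $\phi$ increase from $0$ to $1$, with one constant slope on the intervals $J$ and slope zero elsewhere. Then $T=\iota\circ(\phi\circ\xi_w)_w$ is a collapse, since it acts monotonically on each coordinate of $\mathcal C$. By (S),
$$
y^n=T\circ\Theta\circ v\circ R
$$
is a strong limit of PL embeddings of $Q$. The map $T\circ\Theta$ is locally constant off the new walls, and on them it depends locally only on the transverse coordinates. Therefore
\begin{equation}\label{pointwise}
|\nabla y^n|\le C\ell|\nabla\uu^n|+1/n\quad\text{a.e. in }Q.
\end{equation}

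For each $n$ we take $\zeta$ and the set of omitted levels so small that the slope of $\phi$ is $1+o(1)$ and the following hold outside a subset of $Q$ of measure $1/n$. Where $\nabla\uu^n_w\ne0$, the value $\uu^n_w$ lies inside some $J$. Where $\rank\nabla\uu^n\ge2$, the map $\Psi$ has no effect. This is possible by the coarea formula, and we disregard the exceptional subset below.

\step{Step 7 - Convergence of the gradients:}

We claim that $\nabla y^n\to\nabla(\iota\circ\uu)$ in measure on $Q\setminus P$. Where $\nabla\uu=0$, this follows from \eqref{strong} and \eqref{pointwise}. Where $g\circ R$ lies in an open tetrahedron of $\TT$, the walls are eventually unchanged, and $y^n=\iota((\phi\circ\uu_w)_w)$. Two cases remain.

\emph{Rank two.} Suppose that $g\circ R$ lies in the $2$-skeleton and $\rank\nabla\uu=2$. Exactly two coordinates $\uu_w,\uu_{w'}$ lie in $(0,1)$. By the theorems of Vitali and Fubini, we can cover this set, up to small measure, by finitely many families of parallel squares $\Delta$ on which the pair is, after rescaling, as close as we wish in $W^{1,p}(\Delta)$ to an invertible affine map. By \eqref{strong}, for large $n$ the same holds for $(\uu^n_w,\uu^n_{w'})$ on most of the squares. On such a square, the integral of the absolute Jacobian is nearly the area of the affine image, and the degree is $\pm1$ on most of that image. So most $x\in\Delta$ are the only preimage in $\Delta$ of their value, and this value stays a fixed distance from the image of $\partial\Delta$.

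If $v\circ R(x)$ lay on a superfluous curve, this curve would have intersection number $\pm1$ with $v\circ R|_\Delta$. But the curve lies in a ball that misses $v\circ R(\partial\Delta)$. Hence $v\circ R(x)$ lies in a tube that was kept. Near $x$, the map $\lambda\circ y^n$ thus takes values in the same square of $\mathcal C$ as $\uu(x)$, with coordinates $\phi(\uu^n_w)$ and $\phi(\uu^n_{w'})$. The claim follows in this case.

\emph{Rank one on $F$.} Here $g\circ R$ lies in the $1$-skeleton, and exactly one coordinate $\uu_w$ lies in $(0,1)$. Remove the closures of the other shells from the shell of $w$, and let $\mathcal O$ be the component that contains the image point. It is the product of a disc with an interval, and each of its level discs reaches outside $N$. As before, most points $x$ lie on a short segment $e$, mapped into $\mathcal O$, on which $\uu^n_w$ is close to a nonconstant affine function and takes the value $t=\uu_w^n(x)$ only at $x$.

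Cut the sphere $\{\xi'_w=t\}$ along the other walls, before the exchange. Let $A$ be the piece that contains a fixed point of this sphere in $\mathcal O\setminus N$. The boundary of $A$ lies within $o(1)$ of the other shells. An arc across $\mathcal O$ through the fixed point meets $A$ once. By homotopy invariance, $v\circ R|_e$ also meets $A$, and it can do so only at $x$. The piece $A$ is connected outside $N$ to the boundary of its disc, so the exchange leaves it in that disc. Near $x$, the map $\lambda\circ y^n$ thus takes values in the same edge of $\mathcal C$ as $\uu(x)$, with coordinate $\phi(\uu^n_w)$. This proves the claim.

By \eqref{strong}, \eqref{pointwise} and dominated convergence, the convergence on $Q\setminus P$ holds in $L^p$. Using \eqref{small}, we conclude that
$$
\limsup_{n\to\infty}\|\nabla y^n-\nabla y\|_{L^p(Q)}^p\le C\eps+C\ell^p\int_P|\nabla\uu|^p\le C\eps.
$$
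Since $\eps$ is arbitrary, the theorem is proved.
\end{proof}

\begin{proof}[Proof of Corollary \ref{dirichlet}]
Let $B$ be the unit ball, and extend the limit $y$ by the identity. Conjugating by a dilation close to the identity, we may assume that $y-\id$ has compact support in $B$.

Conjugate the map $\alpha$ from the proof of Lemma~\ref{affine} by the inversion in $\partial B$, and enlarge $S$ so that $\alpha$ omits $0$ and $\infty$. It is now defined on the punctured Poincar\'e ball $B$ and is the identity on some $B_{5a}\setminus\{0\}$. Compose it with a radial diffeomorphism of $\R^3\setminus\{0\}$ onto $\R^3\setminus\overline{B_a}$ that is the identity outside $B_{2a}$. After conjugating $y$ by a fixed diffeomorphism supported in $B$, we may assume that $y=\id$ outside $B_a$.

By Theorem~\ref{main}, approximate $y$ on a large ball by a diffeomorphism $h$. It is close to the identity on any prescribed compact subset of $\R^3\setminus\overline{B_a}$. Keep $h$ on $B_{3a}$ and lift it by $\alpha$ on $B\setminus B_{3a}$, as in Lemma~\ref{affine}. Fill the punctures equivariantly by Lipschitz homeomorphisms, and replace $c$ by a diffeomorphism that is $C^1$-close to it. The result is Lipschitz and has bounded displacement in the hyperbolic metric. It is therefore a Lipschitz homeomorphism of $\overline B$ that fixes $\partial B$. The estimate in Lemma~\ref{affine} shows that it is as close to $y$ as we wish.
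\end{proof}

\begin{thebibliography}{99}
\bibitem{AF} E. Acerbi and N. Fusco, Semicontinuity problems in the calculus of variations, \emph{Arch. Rational Mech. Anal.} \textbf{86} (1984), 125--145.
\bibitem{ACP} G. Alberti, M. Cs\"ornyei and D. Preiss, Structure of null sets in the plane and applications, in \emph{European Congress of Mathematics}, EMS, 2005, 3--22.
\bibitem{Ar} S. Armentrout, Cellular decompositions of 3-manifolds that yield 3-manifolds, \emph{Mem. Amer. Math. Soc.} \textbf{107} (1971).
\bibitem{BCHK} B. Bene\v sov\'a, D. Campbell, S. Hencl and M. Kru\v z\'ik, Non-interpenetration of rods derived by $\Gamma$-limits, arXiv:2402.05601.
\bibitem{Be} F. Bethuel, The approximation problem for Sobolev maps between two manifolds, \emph{Acta Math.} \textbf{167} (1991), 153--206.
\bibitem{Br} Y. Brenier, Polar factorization and monotone rearrangement of vector-valued functions, \emph{Comm. Pure Appl. Math.} \textbf{44} (1991), 375--417.
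\bibitem{Bw} M. Brown, A proof of the generalized Schoenflies theorem, \emph{Bull. Amer. Math. Soc.} \textbf{66} (1960), 74--76.
\bibitem{CDV} D. Campbell, L. D'Onofrio and T. V\'itek, Diffeomorphic approximation of piecewise affine homeomorphisms, arXiv:2507.02854.
\bibitem{DPP} G. De Philippis and A. Pratelli, The closure of planar diffeomorphisms in Sobolev spaces, \emph{Ann. Inst. H. Poincar\'e C} \textbf{37} (2020), 181--224.
\bibitem{DHM} A. Dole\v zalov\'a, S. Hencl and J. Mal\'y, Weak limit of homeomorphisms in $W^{1,n-1}$ and (INV) condition, arXiv:2112.08041.
\bibitem{EK} R. D. Edwards and R. C. Kirby, Deformations of spaces of imbeddings, \emph{Ann. of Math.} \textbf{93} (1971), 63--88.
\bibitem{Ha} A. J. S. Hamilton, The triangulation of 3-manifolds, \emph{Quart. J. Math. Oxford} \textbf{27} (1976), 63--70.
\bibitem{He} S. Hencl, Ball--Evans approximation problem: recent progress and open problems, arXiv:2502.01336.
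\bibitem{HP} S. Hencl and A. Pratelli, Diffeomorphic approximation of $W^{1,1}$ planar Sobolev homeomorphisms, \emph{J. Eur. Math. Soc.} \textbf{20} (2018), 597--656.
\bibitem{IKO} T. Iwaniec, L. V. Kovalev and J. Onninen, Diffeomorphic approximation of Sobolev homeomorphisms, \emph{Arch. Ration. Mech. Anal.} \textbf{201} (2011), 1047--1067.
\bibitem{IO} T. Iwaniec and J. Onninen, Limits of Sobolev homeomorphisms, \emph{J. Eur. Math. Soc.} \textbf{19} (2017), 473--505.
\bibitem{Kn} H. Kneser, Geschlossene Fl\"achen in dreidimensionalen Mannigfaltigkeiten, \emph{Jahresber. Deutsch. Math.-Verein.} \textbf{38} (1929), 248--260.
\bibitem{Ma} S. Matveev, \emph{Algorithmic Topology and Classification of 3-Manifolds}, 2nd ed., Springer, 2007.
\bibitem{Mo} E. E. Moise, \emph{Geometric Topology in Dimensions 2 and 3}, Springer, 1977.
\bibitem{OA} OpenAI, Strong diffeomorphic approximation in three dimensions for $p>2$, and Strong diffeomorphic approximation in three dimensions for $1\le p\le2$, preprints, September 2026, github.com/openai/math.
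\bibitem{RS} C. P. Rourke and B. J. Sanderson, \emph{Introduction to Piecewise-Linear Topology}, Springer, 1972.
\bibitem{Su} D. Sullivan, Hyperbolic geometry and homeomorphisms, in \emph{Geometric Topology}, Academic Press, 1979, 543--555.
\bibitem{Wh1} J. H. C. Whitehead, On $C^1$-complexes, \emph{Ann. of Math.} \textbf{41} (1940), 809--824.
\bibitem{Wh2} J. H. C. Whitehead, The immersion of an open 3-manifold in Euclidean 3-space, \emph{Proc. London Math. Soc.} \textbf{11} (1961), 81--90.
\end{thebibliography}

\end{document}
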